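\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathfrak{H}_g}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
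\newcommand{\defterm}[1]{\textbf{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title[Polynomial bounds for isogeny classes]{On polynomial bounds for intersections between isogeny classes and subvarieties of $\Ag$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the points of a subvariety $V$ of the moduli space $\Ag$ which are isogenous to a given abelian variety $A$ over a number field $K$. Outside the weakly special subvarieties of $V$ of positive dimension, there are known to be only finitely many such points. The known proofs give no polynomial control as $V$ varies.

Our main theorem bounds the number of these points, and the degrees of isogenies joining them to $A$, by a polynomial in the degree of $V$, the degree of $K$ and the Faltings height of $A$. The subvariety is defined over $K$ and may have any dimension. The constants depend only on $g$. For Hodge generic $A$, this is a polynomial form of the whole Andr\'e--Pink--Zannier conjecture.

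We deduce that a Galois orbit of size $d$ in a Hodge generic isogeny class has $O(d^{1-\eta})$ points on a fixed piece of a proper complex or $p$-adic analytic subvariety. The Mumford--Tate conjecture is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives quantitative results in the direction of the Andr\'e--Pink--Zannier conjecture, which describes how an isogeny class of abelian varieties meets a subvariety of the moduli space. Motivated by that conjecture, Orr \cite{Orr17} bounded the degree of a polarized isogeny polynomially in the degree of an unpolarized one. We ask for a polynomial bound on the degree of an isogeny when all that is known about its target is that it lies on a subvariety of given degree. Most of the work consists of turning the Ax--Lindemann theorem into an inequality.

\subsection{Isogeny classes and weakly special subvarieties}

Fix $g \geq 2$. Let $\Ag$ be the coarse moduli space over $\Q$ of principally polarized abelian varieties of dimension $g$, and let $m = g(g+1)/2$ be its dimension. We write $A_x$ for the abelian variety attached to a point $x$, and $\pi \colon \Hg \to \Ag(\C)$ for the uniformization by the Siegel upper half space. Number fields are subfields of $\Qbar \subset \C$. Isogenies are taken over $\Qbar$ and need not respect polarizations. We put
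\[ h(A) = \max(2, h_F(A)), \qquad h(x) = h(A_x), \]
where $h_F$ is the stable Faltings height.

Choose modular forms $\theta_0, \dotsc, \theta_\nu$ for $\Sp_{2g}(\Z)$, of the same even weight and with rational Fourier coefficients, which embed the Satake compactification of $\Ag$ in $\PP^\nu$. Subvarieties of $\Ag$ are closed but may be reducible. We say that $V \subset \Ag$ is \defterm{defined over $K$ in degree $\delta$} if it is the zero set in $\Ag$ of a collection of forms of degree $\delta$ with coefficients in $K$. For any $V$ defined over $K$, one may take $\delta$ to be the sum of the degrees of its components.

An irreducible subvariety $W$ of $\Ag$ is \defterm{weakly special} if it is totally geodesic. Equivalently, an analytic component of $\pi^{-1}(W)$ is a component of the intersection of $\Hg$ with an algebraic variety \cite{UY11}. We write $V^\circ$ for the set of points of $V$ which lie on no weakly special subvariety $W \subset V$ of positive dimension.

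An abelian variety is \defterm{Hodge generic} if its Mumford--Tate group is $\GSp_{2g}$. This property is invariant under isogeny. Because $\Sp_{2g}$ is almost simple, the only weakly special subvariety of positive dimension through a Hodge generic point is $\Ag$ itself. Hence, if $V \neq \Ag$, every Hodge generic point of $V$ is in $V^\circ$.

\subsection{A polynomial bound for isogenies to a subvariety}

Our main result is the following.

\begin{theorem} \label{main}
There exist constants $c$ and $\kappa$, depending only on $g$, with the following property.

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$, and let $V \subset \Ag$ be defined over $K$ in degree $\delta$. Let $\Sigma$ be the set of points of $\Ag$ isogenous to $A$, and put
\[ B = c \, \bigl( \delta \, [K:\Q] \, h(A) \bigr)^\kappa. \]
Then:
\begin{enumerate}
\item for each $x \in \Sigma \cap V^\circ$ there is an isogeny $A \to A_x$ of degree at most $B$;
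\item the set $\Sigma \cap V^\circ$ has at most $B$ elements.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{generic}
If $A$ is Hodge generic and $V \neq \Ag$, then the conclusions of Theorem~\ref{main} hold for all of $\Sigma \cap V$.
\end{corollary}

The height of $V$ does not appear in the bound. A positive power of $\delta$ cannot be avoided in either conclusion, as we show in section~\ref{sec:example}. If $x$ belongs to the polarized isogeny class of $A$, then \cite{Orr17} Theorem~1.3 converts (1) into a polarized isogeny of degree at most $c(A) B^{4g}$.

\subsection{Galois orbits and analytic subvarieties}

Because the bound is polynomial in $\delta$, it can be applied to the auxiliary polynomials of transcendence theory. In this way it gives information about subvarieties which are not algebraic.

Let $v$ be a place of $\Q$ and fix an embedding $\Qbar \to \C_v$, where $\C_\infty = \C$. By an \defterm{analytic chart of dimension $k$} we mean a map from the closed unit polydisc in $\C_v^k$ to $\Ag(\C_v)$ whose homogeneous coordinates, one of which is $1$, are power series over a finite extension of $\Q_v$ converging on a polydisc of radius greater than~$1$.

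\begin{theorem} \label{analytic}
There exists $\eta > 0$, depending only on $g$, with the following property.

Let $A$ be a Hodge generic principally polarized abelian variety of dimension $g$ over a number field $K$, and let $\psi$ be an analytic chart of dimension less than $m$. If $x \in \Ag(\Qbar)$ is isogenous to $A$, then at most
\[ c(A, K, \psi) \, [K(x):K]^{1-\eta} \]
of the conjugates of $x$ over $K$ lie in the image of $\psi$.
\end{theorem}

When $v = \infty$ and the adelic Galois representation of $A$ has open image, estimates of this kind come from equidistribution of Hecke points \cite{COU01}. Openness of the image for Hodge generic $A$ is a case of the Mumford--Tate conjecture, which we do not use.

\subsection{Proof of the polynomial bound}

Both theorems are deduced from a bound for the degree of a single algebraic point.

\begin{theorem} \label{degree}
There exist constants $c$ and $\kappa$, depending only on $g$, with the following property.

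Let $V \subset \Ag$ be defined over a number field $K$ in degree $\delta$, and let $x$ be an algebraic point of $V^\circ$. If the conjugates of $x$ over $K$ fall into $t$ isogeny classes, then
\[ [K(x):K] \leq c \, \bigl( \delta \, [K:\Q] \, h(x) \, t \bigr)^\kappa. \]
\end{theorem}

The proof follows the strategy of Pila and Zannier \cite{PZ08}, as adapted to isogenies in \cite{HP12} and \cite{Orr15}. Isogenies between conjugates of $x$ give integer matrices which lie on a transcendental set. The Pila--Wilkie theorem \cite{PW06} counts these matrices, but its constant depends on $V$ in an uncontrolled way. Polynomial dependence on $\delta$ would follow from the sharp o-minimality conjectured in \cite{BN22}. We obtain what we need directly, by exploiting the fact that each matrix corresponds to an algebraic point of $\Ag$ of known height.

The Ax--Lindemann theorem says that no algebraic curve in $\Hg$ through a point above $x$ is mapped into $V$. A multiplicity estimate and the effective Nullstellensatz express this as a single system of polynomial identities over $K(x)$, valid for all curves of bounded degree. The identities have small coefficients at most conjugates of $x$, and there they give a lower bound for the distance by which a curve must move away from $V$. This allows us to replace the transcendental set by a semialgebraic set of polynomial complexity, to which the parametrization theorem of Binyamini and Novikov \cite{BN19} applies.

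The idea of combining multiplicity estimates with the Nullstellensatz to obtain lower bounds for point counting comes from Binyamini's work on foliations \cite{Bin22}. Counting points near a set, rather than on it, follows Habegger \cite{Hab18}. Averaging over conjugates in order to avoid the boundary of $\Ag$ is a familiar device, used for example in \cite{BSY23}.

\subsection{Relation to the Andr\'e--Pink--Zannier conjecture}

The conjecture asserts that the Zariski closure of $\Sigma \cap V$ is a finite union of weakly special subvarieties. Pink \cite{Pin05} proved it for Galois generic points, and Habegger and Pila \cite{HP12} treated products of modular curves. Orr \cite{Orr15} proved it for curves in $\Ag$, and his method gives the finiteness of $\Sigma \cap V^\circ$ in every dimension. Richard and Yafaev \cite{RY21} proved it for all Shimura varieties of abelian type. These papers treat a fixed subvariety $V$. So does the work of Masser and Zannier \cite{MZ20}, in which $A$ varies.

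Bounds polynomial in the degree were known for transcendental base points, by differential algebra \cite{FS18, Bin17}. Those methods do not apply over number fields. The closest arithmetic predecessor of Theorem~\ref{main} is Binyamini's polynomial bound for special points in powers of the modular curve \cite{Bin22}.

Theorem~\ref{main} falls short of a polynomial form of the full conjecture in one respect. When $A$ is not Hodge generic, the Zariski closure of $\Sigma \cap V$ can have components which lie in $V - V^\circ$, and we prove no bound for these. The hypothesis that $V$ is defined over $K$ is also essential to our argument.

\section{Background: Isogenies, Modular Forms and Degree Bounds}

Here we collect the results on which the proofs depend. In this section the constants implied by $\ll$ and $O(\cdot)$ depend only on $g$, unless stated otherwise. The norm $\norm{\cdot}$ of a vector or matrix is the largest absolute value of an entry.

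\subsection{Heights and isogenies}

Let $h_W$ be the absolute logarithmic Weil height on $\PP^\nu$. By \cite{Fal83},
\begin{equation} \label{eqn:heights}
h_W(x) \ll h(x), \qquad h(A') \leq h(A) + \tfrac12 \log \deg f
\end{equation}
for every $x \in \Ag(\Qbar)$ and every isogeny $f \colon A \to A'$. By the \defterm{joint height} of a finite collection of polynomials over $\Qbar$ we mean the Weil height of the point whose coordinates are $1$ and all their coefficients.

Adding a level~$3$ structure shows that $A_x$ has a model over an extension of $\Q(x)$ of degree $O(1)$. If $f \colon A \to A'$ is a homomorphism between principally polarized abelian varieties, then $f^\dag \colon A' \to A$ denotes its adjoint, and $\Tr$ denotes the trace on first homology.

\begin{lemma} \label{small-isogeny}
Let $A$ and $A'$ be isogenous principally polarized abelian varieties of dimension $g$, defined over a number field of degree $D$. Then there is an isogeny $f \colon A \to A'$ for which both $\Tr(f^\dag f)$ and $\deg f$ are
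\[ \ll \bigl( D \max(h(A), h(A')) \bigr)^{O(1)}. \]
\end{lemma}

\begin{proof}
The form $\Tr(\varphi^\dag \varphi)$ on $\End(A \times A')$ is positive definite and takes integer values. The endomorphism estimate of Masser and W\"ustholz \cite{MW94} states that its discriminant satisfies a bound of the above shape (see \cite{GR23} for an explicit version). All the successive minima are at least $1$, so by Minkowski's second theorem they satisfy such a bound too.

The projection $\End(A \times A') \to \Hom(A, A')$ is orthogonal. Hence $\Hom(A, A') \otimes \Q$ is spanned by $O(1)$ homomorphisms $f_i$ for which $\Tr(f_i^\dag f_i)$ is bounded as required. The function $\deg(\sum n_i f_i)$ is a non-zero polynomial of degree $2g$ in the $n_i$, so it is non-zero for some integers $0 \leq n_i \leq 2g$. This gives $f$. Finally, $\deg f \leq \Tr(f^\dag f)^g$.
\end{proof}

\subsection{Modular forms and their differential equations} \label{ssec:modular}

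Let $\cF \subset \Hg$ be Siegel's fundamental domain. On $\cF$ the real part of $z$ is bounded and $\Imag z \geq c_0 I$ for some $c_0 > 0$. Put
\[ \cG = \{ z \in \Hg : \Imag z \geq \tfrac12 c_0 I \}, \]
and choose $r_0 > 0$ such that $\cG$ contains the closed polydisc of radius $4r_0$ around each point of $\cF$. We use the following classical facts \cite{Fre83}.
\begin{enumerate}
\item[(M1)] Modular forms and their first derivatives are bounded on $\cG$.
\item[(M2)] $\max_i \abs{\theta_i(z)} \gg 1$ on $\cF$, since the $\theta_i$ have no common zero on the Satake compactification.
\item[(M3)] A cusp form is $O(e^{-c \Tr \Imag z})$ on $\cF$ for some $c > 0$.
\end{enumerate}
If $\dist \leq 1$ denotes the chordal distance on $\PP^\nu(\C)$, then (M1) and (M2) give
\begin{equation} \label{eqn:lipschitz}
\dist(\pi(z), \pi(z')) \ll \norm{z - z'} \quad \text{for } z, z' \in \cF.
\end{equation}

Fix finitely many forms over $\Q$ which cut out the boundary of the Satake compactification. Let $\Delta$ be one of them. Then $\Delta(\theta(z))$ is a cusp form and $U = \{ \Delta \neq 0 \}$ is an affine open subset of $\Ag$. These sets $U$ cover $\Ag$.

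Let $\Sym_g$ be the space of symmetric $g \times g$ matrices, with its standard basis $E_1, \dotsc, E_m$. Let $\cB^+$ be the moduli space of principally polarized abelian varieties with a symplectic basis $(\omega, \omega')$ of $H^1_{\mathrm{dR}}$, such that the $g$-tuple $\omega$ spans the Hodge filtration. By \cite{Fon23}, this is a smooth variety over $\Q$. It carries algebraic vector fields $v_1, \dotsc, v_m$ over $\Q$, the higher Ramanujan vector fields, characterized in terms of the Gauss--Manin connection by
\begin{equation} \label{eqn:ramanujan}
\nabla_{v_a} \omega = E_a \omega', \qquad \nabla_{v_a} \omega' = 0.
\end{equation}
The normalized differentials on $\C^g / (z\Z^g + \Z^g)$ and their derivatives define a holomorphic map $p \colon \Hg \to \cB^+(\C)$ lifting $\pi$, which satisfies
\begin{equation} \label{eqn:p}
\partial p / \partial z_a = 2\pi i \; v_a \circ p.
\end{equation}
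The forms $\theta_i$ define regular functions on $\cB^+$ over $\Q$, with $\theta_i(p(z)) = \theta_i(z)$.

Let $\cB$ be the preimage of $U$ in $\cB^+$. It is affine, because after adding a level structure it becomes a torsor under an affine group over an affine variety. Fix a closed embedding of $\cB$ in an affine space over $\Q$, with the $\theta_i$ among the coordinates. Extend the $v_a$ to polynomial vector fields on this space, with rational coefficients.

\begin{lemma} \label{growth}
For $z \in \cF \cap \pi^{-1}(U)$, we have $\norm{p(z)} \ll \abs{\Delta(\theta(z))}^{-O(1)}$.
\end{lemma}

\begin{proof}
Each coordinate of $\cB$ has the form $f/\Delta^k$ with $f$ regular on $\cB^+$. It suffices to show that $f \circ p$ is bounded on $\cF$.

The map $p$ is invariant under translation by integral symmetric matrices, so $f \circ p$ has a Fourier expansion. It is also equivariant for $\GL_g(\Z)$, where $\GL_g$ acts on $\cB^+$ by change of basis, and $f$ lies in a finite-dimensional algebraic representation of $\GL_g$. Since $g \geq 2$, Koecher's principle for vector-valued functions shows that the Fourier expansion is supported on positive semidefinite matrices. An absolutely convergent expansion of this kind is bounded on $\cG$.
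\end{proof}

The Ax--Lindemann theorem for $\Ag$ \cite{PT14} states that the maximal irreducible algebraic subsets of $\pi^{-1}(V)$ map onto weakly special subvarieties. In particular, if $\pi^{-1}(V)$ contains a branch at $z$ of an algebraic curve, then $\pi(z) \notin V^\circ$. We need the corresponding statement at every point of $\cB$, including those outside the image of~$p$.

\begin{lemma} \label{ax-lindemann}
Let $\beta \colon (\C, 0) \to \Sym_g(\C)$ be a non-constant holomorphic germ whose image lies in an algebraic curve. Let $b \colon (\C, 0) \to \cB(\C)$ satisfy
\[ b'(u) = \sum_a \beta_a'(u) \, v_a(b(u)). \]
If the image of $b$ in $\Ag$ is contained in $V$, then the image of $b(0)$ is not in $V^\circ$.
\end{lemma}

\begin{proof}
Trivialize the cohomology along $b$ by parallel transport. By \eqref{eqn:ramanujan}, $\omega'$ is constant and
\[ \omega(u) = \omega(0) + (\beta(u) - \beta(0)) \, \omega'. \]
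The period matrix $z(u) \in \Hg$ is determined rationally by the span of $\omega(u)$, and different values of $\beta(u)$ give different spans. So $z(u)$ parametrizes a branch of an algebraic curve in $\pi^{-1}(V)$, and the Ax--Lindemann theorem applies.
\end{proof}

\subsection{Three polynomial bounds}

In the next two statements, the constants depend only on the number of variables and, in the first, on the degree of the vector field.

\begin{theorem}[\cite{Gab99}] \label{multiplicity}
Let $\Xi$ be a polynomial vector field on a complex affine space which does not vanish at a point $P$. Let $F$ be a polynomial of degree at most $\delta$. If $F$ does not vanish identically on the trajectory of $\Xi$ through $P$, then its order of vanishing at $P$ along this trajectory is $\ll \delta^{O(1)}$.
\end{theorem}

\begin{theorem}[\cite{Kol88}] \label{nullstellensatz}
Let $W, f_1, \dotsc, f_s$ be polynomials of degree at most $D$ over a subfield of $\C$, such that $W$ vanishes at all common complex zeros of the $f_i$. Then $W^k = \sum G_i f_i$, where $k$ and the degrees of the $G_i$ are $\ll D^{O(1)}$.
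\end{theorem}

A semialgebraic set has \defterm{complexity} at most $D$ if it is defined by polynomial equations and strict inequalities whose degrees sum to at most $D$. No condition is imposed on the real coefficients.

\begin{theorem}[\cite{BN19} Theorem~1] \label{parametrization}
Let $X \subset [0,1]^n$ be a semialgebraic set of dimension $k$ and complexity at most $D$, and let $r \geq 1$. Then $X$ is covered by the images of at most $c(n) D^{a(n)} r^k$ maps $(0,1)^k \to X$ of class $C^r$, all of whose Taylor coefficients of order at most $r$ are everywhere bounded by $1$.
\end{theorem}

\section{An Example of Polynomial Growth} \label{sec:example}

The following example shows that the dependence on $\delta$ in Theorem~\ref{main} is correct up to the value of the exponent.

\begin{proposition}
Let $A$ be a Hodge generic principally polarized abelian variety over a number field $K$. For arbitrarily large $\delta$, there is a hypersurface $V$, defined over $K$ in degree $\delta$, such that $\Sigma \cap V^\circ$ has $\gg \delta^m$ elements. For at least one of them, every isogeny from $A$ has degree $\gg \delta^{m/(2g+1)}$.
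\end{proposition}

\begin{proof}
Since $\End A = \Z$, an abelian variety isogenous to $A$ has at most one principal polarization. Counting kernels, we find that $\ll N^{2g+1}$ points of $\Sigma$ are reached by isogenies of degree at most $N$. Thus the second assertion follows from the first.

The set $\Sigma$ is infinite, so the minimal degree of an isogeny $A \to A_x$ is unbounded on $\Sigma$. By Lemma~\ref{small-isogeny} and \eqref{eqn:heights}, so is $d = [K(x):K]$. The forms of degree $\delta$ over $K$, modulo those vanishing on $\Ag$, make up a space of dimension $\gg \delta^m$. Vanishing at $x$ imposes $d$ linear conditions over $K$. Hence there is a hypersurface over $K$, defined in a degree $\delta$ of the order of $d^{1/m}$, which contains all $d$ conjugates of $x$. These points are Hodge generic, so they lie in $V^\circ$.
\end{proof}

\section{Algebraic and Analytic Subvarieties Meeting an Isogeny Class}

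In this section we assume Theorem~\ref{degree} and deduce the other two theorems. Let $A$ be defined over $K$ and let $x$ be isogenous to $A$. Put $d = [K(x):K]$, and let $N$ be the minimal degree of an isogeny $A \to A_x$. By \eqref{eqn:heights} and Lemma~\ref{small-isogeny},
\[ N \ll \bigl( d \, [K:\Q] \, (h(A) + \log N) \bigr)^{O(1)}. \]
The logarithm can be absorbed into the left hand side. Hence
\begin{equation} \label{eqn:N}
N \ll \bigl( d \, [K:\Q] \, h(A) \bigr)^{O(1)}, \qquad h(x) \ll h(A) + \log (d \, [K:\Q]).
\end{equation}
All conjugates of $x$ over $K$ are isogenous to $A$, so we may take $t = 1$ in Theorem~\ref{degree}.

\subsection{Proof that Theorem~\ref{degree} implies Theorem~\ref{main}}

Suppose that $x \in V^\circ$, and write $B_0 = \delta \, [K:\Q] \, h(A)$. Theorem~\ref{degree} and \eqref{eqn:N} give $d \ll (B_0 \log 2d)^{O(1)}$. Therefore $d$, $N$ and $h(x)$ are all $\ll B_0^{O(1)}$. This proves (1).

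By Lemma~\ref{small-isogeny}, there is an isogeny $f \colon A \to A_x$ for which $\deg f$ and $\Tr(f^\dag f)$ are both $\ll B_0^{O(1)}$. The pair $(\ker f, f^\dag f)$ determines $x$. Indeed, the kernel determines $A_x$, while $f^\dag f$ determines the pullback of its polarization to $A$.

There are $\ll B_0^{O(1)}$ possible kernels. The endomorphism $\varphi = f^\dag f$ is symmetric and positive, so $\Tr(\varphi^\dag \varphi) \leq (\Tr \varphi)^2$. It therefore lies in a ball of radius $\ll B_0^{O(1)}$ in $\End A$. This lattice has rank at most $4g^2$, and its non-zero vectors have length at least $1$. So there are $\ll B_0^{O(1)}$ possibilities for $\varphi$, which proves (2). \qed

\subsection{Proof that Theorem~\ref{degree} implies Theorem~\ref{analytic}}

In this proof, constants may depend on $A$, $K$ and $\psi$. Let $k < m$ be the dimension of $\psi$. Suppose that a proportion $\rho > 0$ of the conjugates of $x$ over $K$ lie in its image.

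We first construct a form which is very small on this image. Let $D$ be a large integer and put $T = \lfloor c_1 D^{1+1/m} \rfloor$, where $c_1 > 0$ is a small constant. Choose $\gg D^m$ monomials of degree $D$ which are linearly independent on $\Ag$. Their linear combinations $G$ with integer coefficients in $[0, 2^D)$ number at least $\exp(c_2 D^{m+1})$, for some $c_2 > 0$.

There are constants $C$ and $R > 1$ such that the Taylor coefficients of order $j$ of each $G \circ \psi$ have absolute value at most $C^D R^{-j}$. They lie in a fixed local field. There are at most $T^k$ coefficients of order less than $T$, so to precision $e^{-T}$ there are at most $\exp(O(T^m))$ possibilities for them. If $c_1$ is small enough, two of our forms agree to this precision. Their difference, which we call $G$, does not vanish identically on $\Ag$, and
\[ \abs{G \circ \psi}_v \leq e^{-c_3 T} \]
on the unit polydisc, for some $c_3 > 0$.

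Suppose that $G(x) \neq 0$. For each place $w$ of $\Q$, take the average of
\[ \log \bigl( \abs{G(y)}_w / \norm{y}_w^D \bigr) \]
over the conjugates $y$ of $x$ over $\Q$. By the product formula, these averages sum to $-D h_W(x)$. The displayed quantity is at most $0$ when $w$ is finite and at most $O(D)$ when $w = \infty$. When $w = v$, it is at most $-c_3 T$ for a proportion at least $\rho/[K:\Q]$ of the points $y$. It follows that $\rho T \ll D h(x)$, that is, $D \ll (h(x)/\rho)^m$.

Consequently, if $D$ is a sufficiently large constant multiple of $(h(x)/\rho)^m$, rounded up, then $G(x) = 0$. Let $V$ be the hypersurface $G = 0$. The point $x$ is Hodge generic, so it lies in $V^\circ$. By Theorem~\ref{degree} and \eqref{eqn:N},
\[ d \ll (D h(x))^\kappa \ll \bigl( (\log 2d)/\rho \bigr)^{(m+1)\kappa}. \]
This gives $\rho \ll d^{-\eta}$ with $\eta = 1/(2(m+1)\kappa)$. \qed

\section{Bound for the Degree of a Point}

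We now prove Theorem~\ref{degree}.

\subsection{Notation and outline of the proof}

Let $\Omega$ be the set of conjugates of $x$ over $K$. Put
\[ d = \abs{\Omega}, \qquad h = h(x), \qquad M = \delta h \geq 2, \qquad n = 4g^2. \]
We identify $2g \times 2g$ matrices with points of $\A^n$. Choose $\Delta$ as in section~\ref{ssec:modular} so that $x \in U$. Then $\Omega \subset U$.

Fix a number $\epsilon \in (0,1)$, to be chosen at the end in terms of $g$. \emph{In this section, implied constants may depend on $g$ and $\epsilon$, while the exponents $a_1$ and $a_2$ depend only on~$g$.} The final step of the proof relies on this distinction.

We shall attach distinct integer matrices $\gamma$ to at least $d/2t$ points of $\Omega$. We then construct polynomials $R_1, \dotsc, R_n$ of bounded degree, one at a time, which vanish with independent differentials on a substantial part of this set of matrices. A system of $n$ such polynomials has only $O(1)$ non-singular solutions. So $d$ is bounded in terms of the proportion of matrices which survives the $n$ steps.

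\subsection{Integer points near a semialgebraic set}

The polynomials will be supplied by the following variant of the method of Bombieri and Pila \cite{BP89}.

\begin{lemma} \label{interpolation}
There are an exponent $a_1$ and an integer $e \geq 1$, the latter depending on $g$ and $\epsilon$, such that the following holds for all sufficiently large $H$.

Let $w = (w_1, \dotsc, w_l)$ be $l \geq 1$ of the coordinates on $\R^n$. Let $X \subset (-2H, 2H)^n$ be a semialgebraic set of dimension less than $l$ and complexity at most $D$. Then there are $\ll D^{a_1} H^{n\epsilon}$ non-zero polynomials in $\Z[w]$, of degree at most $e$ and with coefficients bounded by $H^e$, such that every point of $\Z^n$ within distance $H^{-3e}$ of $X$ is a zero of one of them.
\end{lemma}

\begin{proof}
Put $r = \lceil 3e/\epsilon \rceil$, and choose $e$ so large that
\begin{equation} \label{eqn:e}
\binom{e+l}{l} \geq 2r^{l-1} + 1 \quad \text{for } 1 \leq l \leq n.
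\end{equation}
After rescaling, Theorem~\ref{parametrization} covers $X$ by the images of $\ll D^{a_1}$ maps $\phi$, in at most $l-1$ variables, whose derivatives of order at most $r$ are $O(H)$. Divide the domain of each $\phi$ into $\ll H^{n\epsilon}$ cubes of side at most $H^{-\epsilon}$. We find one polynomial for each cube.

Consider the polynomials $Q \in \Z[w]$ of degree at most $e$ with coefficients in $[0, H^e]$. The derivatives of $Q \circ \phi$ of order at most $r$ are $O(H^{2e})$. At the centre of the cube, there are at most $r^{l-1}$ Taylor coefficients of order less than $r$. To precision $1/(4r^n)$, they take $\ll H^{2e r^{l-1}}$ possible values. By \eqref{eqn:e}, two polynomials agree to this precision once $H$ is large. Let $Q$ now denote their difference.

By Taylor's theorem,
\[ \abs{Q \circ \phi} \leq \tfrac14 + O(H^{2e - \epsilon r}) \leq \tfrac14 + O(H^{-e}) \]
on the cube. The gradient of $Q$ is $O(H^{2e})$ on $[-3H, 3H]^n$. So $\abs{Q} < 1$ at every point within distance $H^{-3e}$ of the image of the cube. If such a point is integral, then $Q$ vanishes there.
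\end{proof}

From now on $e$ is fixed as in Lemma~\ref{interpolation}.

\subsection{An algebraic form of the Ax--Lindemann theorem}

Let $F_1, \dotsc, F_s$ be the reduced echelon basis of the space of forms of degree $\delta$ which vanish on $\Omega$. These forms have coefficients in $K$, and their common zeros in $\Ag$ lie in $V$. The space is cut out by $\ll \delta^{O(1)}$ independent linear conditions, each of which is evaluation at a conjugate of $x$. By Cramer's rule and \eqref{eqn:heights}, both $s$ and the joint height of the $F_j$ are $\ll M^{O(1)}$. This choice of equations is what removes the height of $V$ from our bounds.

For $\tau \in \Sym_g$ and a matrix $\gamma$ with $g \times g$ blocks $\gamma_{11}, \gamma_{12}, \gamma_{21}, \gamma_{22}$, put
\[ q(\gamma, \tau) = \det(\tau \gamma_{12} + \gamma_{22}). \]
Let $\zeta(\gamma, \tau) \in \Sym_g$ be the symmetric part of
\[ (\tau \gamma_{12} + \gamma_{22})^{-1} (\tau \gamma_{11} + \gamma_{21}). \]
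Its coordinates have the form $\zeta_a = Z_a/q$, where the $Z_a$ are polynomials over $\Q$.

Given a tuple $\mathbf{R} = (R_1, \dotsc, R_{n-1})$ of polynomials in $\gamma$ of degree at most $e$, define a vector field $\xi_{\mathbf{R}}$ on $\A^n$ by
\[ \xi_{\mathbf{R}}(f) = \det(dR_1, \dotsc, dR_{n-1}, df). \]
Near a point where $\xi_{\mathbf{R}} \neq 0$, the level sets of $\mathbf{R}$ are smooth algebraic curves, and they are the trajectories of $\xi_{\mathbf{R}}$.

We treat all these curves at once. Consider the affine space with coordinates
\[ (\mathbf{R}, \tau, \varpi, \gamma, \sigma, b), \]
where $\mathbf{R}$ stands for the coefficients of the $R_i$, $\varpi$ and $\sigma$ are scalars, and $b$ runs over the affine space containing $\cB$. Its dimension is $O(1)$. Put
\[ W_a = \varpi \bigl( \sigma \, \xi_{\mathbf{R}}(Z_a) - \sigma^2 Z_a \, \xi_{\mathbf{R}}(q) \bigr), \]
so that $W_a = \varpi \, \xi_{\mathbf{R}}(\zeta_a)$ wherever $\sigma q = 1$. Let $\Xi$ be the vector field which kills $\mathbf{R}$, $\tau$ and $\varpi$ and satisfies
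\[ \Xi\gamma = \xi_{\mathbf{R}}(\gamma), \qquad \Xi\sigma = -\sigma^2 \xi_{\mathbf{R}}(q), \qquad \Xi b = \sum_a W_a \, v_a(b). \]
It is a polynomial vector field over $\Q$, and it depends only on $g$, $\epsilon$ and $\Delta$. It is tangent to the variety defined by the conditions $\sigma q = 1$ and $b \in \cB$. For $y \in \Omega$, let $\cY_y$ be the closed subset of this variety on which $b$ lies above $y$. We regard $F_j$ as the polynomial $F_j(\theta(b))$.

\begin{proposition} \label{identity}
There is an integer $\mu \ll \delta^{O(1)}$ for which we have identities
\begin{equation} \label{eqn:identity}
W_a^\mu = \sum_{i=0}^{\mu} \sum_{j=1}^{s} G_{aij} \, \Xi^i F_j \quad \text{on } \cY_x \qquad (1 \leq a \leq m).
\end{equation}
Here the $G_{aij}$ are polynomials over $K(x)$ whose degrees and joint height are $\ll M^{O(1)}$.
\end{proposition}

\begin{proof}
Let $\mu_0 \ll \delta^{O(1)}$ be the bound given by Theorem~\ref{multiplicity} for $\Xi$ and polynomials of degree $\delta$. We claim that the $W_a$ vanish at every complex point of $\cY_x$ at which $\Xi^i F_j = 0$ for all $i \leq \mu_0$ and all $j$.

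Suppose that some $W_a$ does not vanish at such a point. Then $\xi_{\mathbf{R}} \neq 0$ there, and hence $\Xi \neq 0$. By Theorem~\ref{multiplicity}, every $F_j$ vanishes identically on the trajectory through the point. Thus the component $b(u)$ of the trajectory lies above $V$. The component $\gamma(u)$ lies on an algebraic curve. So the germ
\[ \beta(u) = \varpi \, \zeta(\gamma(u), \tau) \]
also lies on an algebraic curve, and it is non-constant because $\beta_a' = W_a$. Lemma~\ref{ax-lindemann} now contradicts the hypothesis that $x \in V^\circ$. This proves the claim.

Normalize $x$ so that one coordinate is $1$. The set $\cY_x$ is defined by fixed equations over $\Q$, together with $x_k \theta_l = x_l \theta_k$ for all $k$ and $l$. Apply Theorem~\ref{nullstellensatz} to these equations and the polynomials $\Xi^i F_j$ with $i \leq \mu_0$. This gives identities \eqref{eqn:identity} in which $\mu \geq \mu_0$ and all degrees are $\ll \delta^{O(1)}$.

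Finding the coefficients of such an identity, including the multipliers of the equations of $\cY_x$, is a linear problem over $K(x)$ of size $\ll \delta^{O(1)}$. Its entries have joint height $\ll M^{O(1)}$, since $\Xi$ is fixed and is applied $\ll \delta^{O(1)}$ times. Cramer's rule provides a solution of joint height $\ll M^{O(1)}$.
\end{proof}

Conjugating over $K$, we obtain identities \eqref{eqn:identity} on $\cY_y$ for every $y \in \Omega$, with the same forms $F_j$. We denote their multipliers by $G_{aij}^y$. We shall make no further use of the hypothesis that $x \in V^\circ$.

\subsection{Choice of conjugates and matrices}

Applying an automorphism of $\Qbar$ to $K$, $\Omega$, the $F_j$ and the $G^y_{aij}$ preserves the identities. It also preserves the numbers $d$, $h$, $t$ and $[K:\Q]$.

\begin{lemma} \label{conjugates}
After applying a suitable automorphism of $\Qbar$, we have
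\begin{equation} \label{eqn:energy}
\sum_{y \neq y' \in \Omega} \log \frac{1}{\dist(y, y')} \ll h d^2.
\end{equation}
Furthermore, there are $\tau \in \cF$ with $\norm{\tau} \ll h$ and a set $S_0 \subset \Z^n$ with $\abs{S_0} \geq d/2t$, such that the following hold for $\gamma \in S_0$.
\begin{enumerate}
\item $\norm{\gamma} \ll (d \, [K:\Q] \, h)^{a_2}$ for some exponent $a_2 \geq 1$, and $\abs{q(\gamma, \tau)} \gg h^{-g/2}$.
\item The point $z_\gamma = \zeta(\gamma, \tau)$ is in $\cF$, and $\gamma \mapsto y_\gamma = \pi(z_\gamma)$ is an injection $S_0 \to \Omega$.
\item $\norm{z_\gamma} \ll h$ and $\norm{p(z_\gamma)} \leq \exp(O(h))$.
\item The coefficients of the $F_j$ and of the $G^{y_\gamma}_{aij}$ have absolute value at most $\exp(M^{O(1)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y \in \Omega$, put
\[ \ell_1(y) = \log^+ \bigl( \norm{y}^{\deg \Delta} / \abs{\Delta(y)} \bigr). \]
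Let $\ell_2(y)$ be the largest value of $\log^+\abs{\cdot}$ on the coefficients of the $F_j$ and the $G^y_{aij}$. When we average over $\Gal(\Qbar/\Q)$, the mean of $\ell_1(y)$ is $\ll h$ by \eqref{eqn:heights}, and the mean of $\ell_2(y)$ is $\ll M^{O(1)}$. For $y \neq y'$, the mean of $\log(1/\dist(y, y'))$ is $\ll h$ by Liouville's inequality.

All these quantities are non-negative. So there is a single automorphism after which \eqref{eqn:energy} holds and the averages of $\ell_1$ and $\ell_2$ over $\Omega$ are $\ll h$ and $\ll M^{O(1)}$ respectively. At least half of the points of $\Omega$ then satisfy $\ell_1(y) \ll h$ and $\ell_2(y) \ll M^{O(1)}$. Among these we can choose a set $\Omega'$ of at least $d/2t$ mutually isogenous points.

For each $y \in \Omega'$, choose $z \in \cF$ above $y$. By (M2), $\abs{\Delta(\theta(z))} \geq \exp(-O(h))$. The bounds in (3) follow from (M3) and Lemma~\ref{growth}, and (4) holds by the choice of $\Omega'$.

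Fix $y_0 \in \Omega'$ and let $\tau$ be the chosen point above it. Lemma~\ref{small-isogeny} gives an isogeny $f \colon A_y \to A_{y_0}$ for which $\Tr(f^\dag f)$ is bounded by a power of $d \, [K:\Q] \, h$, with exponent depending only on $g$. Let $\alpha$ and $\gamma$ be its analytic and rational representations, so that
\[ \alpha \, (z \;\; I) = (\tau \;\; I) \, \gamma. \]
Then $\alpha = \tau\gamma_{12} + \gamma_{22}$ and $z = \zeta(\gamma, \tau)$. Let $S_0$ be the set of these matrices $\gamma$. Property (2) is clear.

For the Riemann forms, the standard basis vectors of both period lattices have length $\ll h^{1/2}$, and $f$ has operator norm at most $\Tr(f^\dag f)^{1/2}$. Up to sign, the entries of $\gamma$ are the symplectic pairings between the images of the first basis and the second basis. Hence $\norm{\gamma} \ll h \Tr(f^\dag f)^{1/2}$. Finally, comparing covolumes gives
\[ \abs{\det \alpha}^2 \det \Imag z = \deg f \cdot \det \Imag \tau \gg 1, \]
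and so $\abs{q(\gamma, \tau)} \gg h^{-g/2}$.
\end{proof}

We now fix $\tau$ and omit it from the notation for $q$ and $\zeta$. Put
\begin{equation} \label{eqn:H}
H = C_1 \, (d \, [K:\Q] \, M)^{a_2},
\end{equation}
where the constant $C_1$ is so large that Lemma~\ref{interpolation} applies and $S_0 \subset (-H, H)^n$. Let $f_j(z) = F_j(\theta(z))$. These functions vanish at every $z_\gamma$. By (M1), they are bounded by $\exp(M^{O(1)})$ on $\cG$.

\subsection{The inductive step}

Say that a subset $S \subset S_0$ has \defterm{level $k$} if there are polynomials $R_1, \dotsc, R_k \in \Z[\gamma]$, of degree at most $e$ and with coefficients $O(H^e)$, which vanish on $S$ and whose differentials are linearly independent at every point of $S$. The set $S_0$ has level~$0$.

\begin{proposition} \label{step}
There is a constant $C_2$ with the following property. Let $S$ have level $k < n$, and suppose that $\abs{S} \geq \max(C_2, d/\Lambda)$, where $\Lambda \geq 1$. Then $S$ contains a set of level $k+1$ with at least $d/\Lambda'$ elements, where
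\[ \Lambda' \ll M^{O(1)} \Lambda^{2a_1 + 1} H^{(n+1)\epsilon}. \]
\end{proposition}

\begin{proof}
After replacing $S$ by a subset of size $\gg \abs{S}$, we may assume that a fixed $k \times k$ minor $J$ of the Jacobian matrix of $R_1, \dotsc, R_k$ does not vanish on $S$. (If $k = 0$, then $J = 1$.) Its values on $S$ are integers, so $\abs{J} \geq 1$ there. Let $w_1, \dotsc, w_l$ be the $l = n-k$ coordinates which do not index the columns of this minor. They are local coordinates on the $l$-dimensional manifold
\[ Y = \{ \gamma \in (-2H, 2H)^n : R_1 = \dotsb = R_k = 0, \; J \neq 0, \; q \neq 0 \}. \]

For $1 \leq i \leq l$, let $\xi_i$ be the vector field $\xi_{\mathbf{R}}$, where $\mathbf{R}$ consists of $R_1, \dotsc, R_k$ and the $w_{i'}$ with $i' \neq i$. It has real coefficients, and on $Y$ it is equal to $\pm J \, \partial/\partial w_i$.

Put
\[ T = C_3 M \Lambda^2 \log H, \]
where $C_3$ is a large constant. Call a point of $Y$ \defterm{flat} if
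\[ \abs{\xi_i \zeta_a} < \exp(-T) \abs{J} \quad \text{for all } i \text{ and } a. \]
At a flat point, motion along $Y$ hardly changes the period matrix, so the identities \eqref{eqn:identity} give little information. We first show that such points are in a minority.

\begin{claim} \label{few-flat}
If $C_2$ and $C_3$ are large enough, then at most half of the points of $S$ are flat.
\end{claim}

The flat points form a semialgebraic set of complexity $O(1)$, independently of $T$. By Theorem~\ref{parametrization} with $r = 1$, this set is covered by the images of $O(1)$ maps from cubes, with first derivatives $O(H)$. The composite of $\zeta$ with each of these maps has first derivatives $O(H\exp(-T))$. Hence $\zeta$ sends the flat points into $O(1)$ sets of diameter $O(H\exp(-T))$.

Suppose that more than half of the points of $S$ are flat. Since $\abs{S}$ is large, there are $\gg \abs{S}^2$ pairs of distinct points $\gamma, \gamma' \in S$ for which $z_\gamma$ and $z_{\gamma'}$ lie in the same one of these sets. For each such pair, \eqref{eqn:lipschitz} gives
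\[ \log(1/\dist(y_\gamma, y_{\gamma'})) \geq T - \log H - O(1) \geq T/2. \]
Now \eqref{eqn:energy} implies that $\abs{S}^2 T \ll h d^2$, and so $T \ll h\Lambda^2$. The implied constant does not depend on $C_3$, so this is impossible when $C_3$ is large.

\begin{claim} \label{escape}
There is a number $\alpha_0 \geq \exp(-M^{O(1)} T)$ with the following property. Each non-flat point $\gamma \in S$ is the start of a path in $Y$ such that
\begin{enumerate}
\item the path stays within distance $H^{-3e}$ of $\gamma$;
\item its image under $\zeta$ stays within distance $r_0$ of $z_\gamma$;
\item $\abs{f_j \circ \zeta} \geq \alpha_0$ at its end point, for some $j$.
\end{enumerate}
\end{claim}

Choose $\xi = \xi_{\mathbf{R}}$ among the $\xi_i$, and choose $a$, such that $\abs{\xi\zeta_a(\gamma)} \geq \exp(-T)$. Let $\gamma(u)$ be the trajectory of $\xi$ starting at $\gamma$. The coefficients of $\xi$, $J$, $q$ and the $Z_a$, as well as $\norm{\gamma}$ and $\abs{q(\gamma)}^{-1}$, are at most $H^{O(1)}$. So there is a radius $\rho = H^{-O(1)}$ such that $\gamma(u)$ is holomorphic for $\abs{u} \leq \rho$, avoids the zeros of $J$ and $q$, and satisfies (1) and (2) on this disc. For real $u$ it lies in $Y$.

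By \eqref{eqn:p}, the germ
\[ u \mapsto \bigl( \mathbf{R}, \, \tau, \, 2\pi i, \, \gamma(u), \, 1/q(\gamma(u)), \, p(\zeta(\gamma(u))) \bigr) \]
is a trajectory of $\Xi$. Its initial point $P$ lies in $\cY_{y_\gamma}$. Therefore, if we put $\varphi_j(u) = f_j(\zeta(\gamma(u)))$, the derivatives of $\varphi_j$ at $0$ are the numbers $\Xi^i F_j(P)$.

Evaluate \eqref{eqn:identity} at $P$. The left hand side has absolute value at least $\exp(-\mu T)$. By Lemma~\ref{conjugates}, the coordinates of $P$ are at most $\exp(O(M \log H))$, and hence the values $G^{y_\gamma}_{aij}(P)$ are at most $\exp(M^{O(1)} \log H)$. We deduce that
\[ \abs{\varphi_j^{(i)}(0)} \geq \exp(-M^{O(1)} T) \]
for some $j$ and some $i \leq \mu$. By Cauchy's inequality, a lower bound of the same form holds for the maximum of $\abs{\varphi_j}$ on the disc $\abs{u} \leq \rho/2$.

The two constants theorem provides an absolute constant $c \in (0,1)$ such that
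\[ \max_{\abs{u} \leq \rho/2} \abs{\varphi_j} \leq \Bigl( \max_{0 \leq u \leq \rho/2} \abs{\varphi_j} \Bigr)^{c} \Bigl( \max_{\abs{u} \leq \rho} \abs{\varphi_j} \Bigr)^{1-c}. \]
The last maximum is at most $\exp(M^{O(1)})$, because $\zeta(\gamma(u)) \in \cG$. Thus $\abs{\varphi_j(u)} \geq \exp(-M^{O(1)} T)$ for some real $u \in [0, \rho/2]$. This proves Claim~\ref{escape}.

\medskip

We now pass from the $f_j$ to a polynomial. There are $\ll M^{O(1)}$ choices of $j$, and $\norm{z_\gamma} \ll h$. So, by Claim~\ref{few-flat}, we can find a set $S' \subset S$ of non-flat points, with $\abs{S'} \gg M^{-O(1)} \abs{S}$, such that the same $j$ works in Claim~\ref{escape} for all $\gamma \in S'$ and all the corresponding $z_\gamma$ lie within distance $r_0$ of a single point $z_* \in \cF$.

Let $f^*$ be the Taylor polynomial of $f_j$ at $z_*$ of degree $D$. The function $f_j$ is bounded by $\exp(M^{O(1)})$ on the polydisc of radius $4r_0$ around $z_*$. Hence, for some $D \ll M^{O(1)} T$, we have
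\[ \abs{f_j - f^*} \leq 2^{-D} \exp(M^{O(1)}) < \alpha_0/4 \]
on the polydisc of radius $2r_0$. Since $f_j(z_\gamma) = 0$, the function $\abs{f^* \circ \zeta}$ is less than $\alpha_0/4$ at the start of the path attached to $\gamma \in S'$, and greater than $3\alpha_0/4$ at its end.

This function is semialgebraic on $Y$, so only finitely many of its level sets have dimension $l$. Choose $\alpha_1 \in (\alpha_0/4, 3\alpha_0/4)$ for which
\[ X = \{ \gamma \in Y : \abs{f^*(\zeta(\gamma))} = \alpha_1 \} \]
has dimension less than $l$. Clearing denominators shows that $X$ has complexity $O(D)$. By the intermediate value theorem, every point of $S'$ is within distance $H^{-3e}$ of $X$.

Lemma~\ref{interpolation} now gives a non-zero polynomial $Q \in \Z[w]$ which vanishes at
\[ \gg \abs{S'} \, D^{-a_1} H^{-n\epsilon} \]
points of $S'$. If $Q$ has multiplicity $i$ at one of these points, then some partial derivative of $Q$ of order $i-1$ vanishes there and has non-zero differential. There are $O(1)$ non-zero partial derivatives, so a single one works for a proportion $\gg 1$ of the points. Call it $R_{k+1}$.

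The differential of $R_{k+1}$ is a non-zero combination of $dw_1, \dotsc, dw_l$. Since $J \neq 0$, it is independent of $dR_1, \dotsc, dR_k$. We have therefore found a set of level $k+1$. The bound for $\Lambda'$ follows from $D \ll M^{O(1)} \Lambda^2 \log H$ and $(\log H)^{a_1} \ll H^\epsilon$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{degree}]
Start with $S_0$ and $\Lambda_0 = 2t$, and apply Proposition~\ref{step} for as long as possible. By induction, the set of level $k$ has at least $d/\Lambda_k$ elements, where
\[ \Lambda_k \ll M^{O(1)} \bigl( t H^{(n+1)\epsilon} \bigr)^{(2a_1+2)^k}. \]
The process stops either at a set with fewer than $C_2$ elements or at a set of level $n$. A set of level $n$ has at most $e^n$ elements, by B\'ezout's theorem. In both cases, writing $a_3 = (2a_1+2)^n$, we obtain
\[ d \ll M^{O(1)} \, t^{a_3} H^{(n+1) a_3 \epsilon}. \]

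The exponents $a_2$ and $a_3$ do not depend on $\epsilon$. We may therefore take
\[ \epsilon = \frac{1}{2(n+1) a_2 a_3}, \]
after which all implied constants depend only on $g$. By \eqref{eqn:H},
\[ d \ll M^{O(1)} \, t^{a_3} \, (d \, [K:\Q])^{1/2}. \]
Hence $d \ll (\delta h)^{O(1)} \, t^{2a_3} \, [K:\Q]$, as required.
\end{proof}

\begin{thebibliography}{COU01}

\bibitem[Bin17]{Bin17}
G.~Binyamini, \emph{Bezout-type theorems for differential fields}, Compos. Math. \textbf{153} (2017), 867--888.

\bibitem[Bin22]{Bin22}
G.~Binyamini, \emph{Point counting for foliations over number fields}, Forum Math. Pi \textbf{10} (2022), e6.

\bibitem[BN19]{BN19}
G.~Binyamini and D.~Novikov, \emph{Complex cellular structures}, Ann. of Math. (2) \textbf{190} (2019), 145--248.

\bibitem[BN22]{BN22}
G.~Binyamini and D.~Novikov, \emph{Tameness in geometry and arithmetic: beyond o-minimality}, Proceedings of the International Congress of Mathematicians, 2022.

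\bibitem[BP89]{BP89}
E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[BSY23]{BSY23}
G.~Binyamini, H.~Schmidt and A.~Yafaev, \emph{Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach}, Math. Ann. \textbf{385} (2023), 961--973.

\bibitem[COU01]{COU01}
L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[Fal83]{Fal83}
G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[Fon23]{Fon23}
T.~J. Fonseca, \emph{Higher Ramanujan equations and periods of abelian varieties}, Mem. Amer. Math. Soc. \textbf{281} (2023).

\bibitem[Fre83]{Fre83}
E.~Freitag, \emph{Siegelsche Modulfunktionen}, Grundlehren der Mathematischen Wissenschaften, vol.~254, Springer-Verlag, Berlin, 1983.

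\bibitem[FS18]{FS18}
J.~Freitag and T.~Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. \textbf{20} (2018), 119--136.

\bibitem[Gab99]{Gab99}
A.~Gabrielov, \emph{Multiplicity of a zero of an analytic function on a trajectory of a vector field}, The Arnoldfest, Fields Inst. Commun., vol.~24, Amer. Math. Soc., 1999, pp.~191--200.

\bibitem[GR23]{GR23}
\'E.~Gaudron and G.~R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enies}, M\'em. Soc. Math. Fr. \textbf{176} (2023).

\bibitem[Hab18]{Hab18}
P.~Habegger, \emph{Diophantine approximations on definable sets}, Selecta Math. (N.S.) \textbf{24} (2018), 1633--1675.

\bibitem[HP12]{HP12}
P.~Habegger and J.~Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. \textbf{148} (2012), 1--27.

\bibitem[Kol88]{Kol88}
J.~Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. \textbf{1} (1988), 963--975.

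\bibitem[MW94]{MW94}
D.~Masser and G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994), 641--653.

\bibitem[MZ20]{MZ20}
D.~Masser and U.~Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. (2) \textbf{191} (2020), 635--674.

\bibitem[Orr15]{Orr15}
M.~Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. \textbf{705} (2015), 211--231.

\bibitem[Orr17]{Orr17}
M.~Orr, \emph{On compatibility between isogenies and polarizations of abelian varieties}, Int. J. Number Theory \textbf{13} (2017), 673--704.

\bibitem[Pin05]{Pin05}
R.~Pink, \emph{A combination of the conjectures of Mordell--Lang and Andr\'e--Oort}, Geometric methods in algebra and number theory, Progr. Math., vol.~235, Birkh\"auser, 2005, pp.~251--282.

\bibitem[PT14]{PT14}
J.~Pila and J.~Tsimerman, \emph{Ax--Lindemann for $\mathcal{A}_g$}, Ann. of Math. (2) \textbf{179} (2014), 659--681.

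\bibitem[PW06]{PW06}
J.~Pila and A.~J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem[PZ08]{PZ08}
J.~Pila and U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. \textbf{19} (2008), 149--162.

\bibitem[RY21]{RY21}
R.~Richard and A.~Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, arXiv:2111.11216.

\bibitem[UY11]{UY11}
E.~Ullmo and A.~Yafaev, \emph{A characterization of special subvarieties}, Mathematika \textbf{57} (2011), 263--273.

\end{thebibliography}

\end{document}
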